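\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\EE{\mathbf E}\def\HH{\mathbf H}
\def\E{\mathscr E}\def\D{\mathscr D}\def\F{\mathscr F}\def\A{\mathscr A}
\def\LL{\mathscr L}\def\G{\mathscr G}\def\RR{\mathbf R}
\def\dd{\mathrm d}\def\<{\langle}\def\>{\rangle}
\def\Ric{\mathrm{Ric}}\def\Hess{\mathrm{Hess}\,}\def\Var{\mathrm{Var}}
\def\Ent{\mathrm{Ent}}\def\msd{\mathrm{msd}}\def\sd{\mathrm{sd}}

\title{\bf Reptation of Random Strings with Values in a Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stochastic heat equation, defined by its Dirichlet form, for a string of length $2L\le\infty$ in a periodic Riemannian manifold whose cell has a non-elementary hyperbolic fundamental group. Examples are abelian covers of closed negatively curved manifolds and the Rouse chain in a periodic array of hard obstacles. We prove that the mean square displacement is successively of order $t^{1/2}$, $t^{1/4}$, $(t/L)^{1/2}$ and $t/L^2$, with crossovers at times $1$, $L^2$ and $L^3$, and that the relaxation time is of order $L^3$. These are the reptation laws predicted by de Gennes in 1971.

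We also prove that no compact cell makes the string slower. On every closed manifold the Poincar\'e and log-Sobolev inequalities hold with constants $CL^3$ and $CL^4$, and both orders are attained in negative curvature.
\end{abstract}

\section{Introduction}

This paper takes up the study of long strings begun by Chen, Wu, Zhu and Zhu \cite{CWZZ}, and is motivated by de Gennes' theory of entangled polymers \cite{dG}. A random string in a Riemannian manifold $M$ follows the Langevin dynamics of the energy $\frac12\int|\partial_xX|^2\dd x$. Formally,
\begin{equation}\label{she}
\partial_tX=\tfrac12\nabla_x\partial_xX+\xi,
\end{equation}
where $\xi$ is a space-time white noise tangent to $M$. In $\R^n$ this is Funaki's random string \cite{Fun83}, known in polymer physics as the Rouse chain. On manifolds it was solved with coloured noise in \cite{Fun92}, and with white noise, locally in time, in \cite{BGHZ}. In \cite{RWZZ,CWZZ} the dynamics is defined for all times by the $L^2$-Dirichlet form
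$$\E(F,F)=\frac12\int|DF|_{\HH}^2\,\dd\mu,$$
where $\mu$ is the law of Brownian motion on $M$. We use this definition throughout.

For infinite strings, \cite{CWZZ} proves a log-Sobolev inequality when the Ricci curvature is strictly positive, and non-ergodicity when $M$ is not Liouville, as happens for hyperbolic space. For finite strings in negative curvature, the martingale method of \cite{GW,RWZZ} gives constants that grow exponentially with the length. These results leave open how a long string moves in negative curvature.

Polymer physics suggests an answer. A chain among fixed obstacles cannot change the way it winds around them, except at its ends. De Gennes \cite{dG} argued that it is therefore confined to a tube, along which it slides like a snake, and deduced a set of power laws (see also \cite{DE}). These laws have been studied extensively in lattice models in which stored length hops along the chain \cite{EE,Rub,ESB,LD}; for the repton model, Pr\"ahofer and Spohn \cite{PS} proved rigorous bounds on the diffusion constant. The description of the tube as a geodesic in a tree or in the hyperbolic plane also comes from physics \cite{KN,Nec}. As far as we know, the laws had not been proved for the Rouse dynamics itself. We prove them for strings parametrized by $[-L,L]$ with free ends, and for infinite strings.

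Let $M$ be compact, possibly with a boundary, which acts as a hard obstacle. Call $M$ \emph{entangling} if it has a Galois cover $\tilde M$ whose deck group is a non-elementary hyperbolic group. A $\Z^d$-cover $\hat M$ of $M$ is \emph{entangling} if $\tilde M$ can be chosen to cover $\hat M$. Both conditions are topological. The following periodic manifolds are entangling:
\begin{itemize}
\item $\R^2$ minus disjoint congruent discs centred at the points of $\Z^2$, and $\R^3$ minus a smooth periodic thickening of the edges of the cubic lattice (the cells have free fundamental groups of rank $2$ and $3$);
\item a periodic surface whose cell has genus at least two;
\item any $\Z^d$-cover of a closed manifold of negative sectional curvature.
\end{itemize}

\textbf{For the displacement}: let $\msd_L(t)$ be the mean square displacement in $\hat M$ of the midpoint of the string, in equilibrium. If $\hat M$ is entangling then, uniformly in $t>0$ and $1\le L\le\infty$,
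\begin{equation}\label{law}
\msd_L(t)\asymp\Lambda_L(t):=
\begin{cases}
t^{1/2},&t\le1,\\
t^{1/4},&1\le t\le L^2,\\
(t/L)^{1/2},&L^2\le t\le L^3,\\
t/L^2,&t\ge L^3
\end{cases}
\end{equation}
(Theorem \ref{T4}). Thus a point of an infinite string travels a distance $t^{1/8}$ in root mean square, against $t^{1/4}$ in flat space. The lower bound in \eqref{law} holds for every $\hat M$ (Theorem \ref{T31}).

\textbf{For the relaxation}: the relaxation time is $O(L^3)$ for every $M$, and is of order $L^3$ if $M$ is entangling. When $\partial M=\emptyset$, the Poincar\'e and log-Sobolev constants are $O(L^3)$ and $O(L^4)$ without any curvature assumption, and they have exactly these orders if $M$ is entangling (Theorems \ref{T32} and \ref{T4}).

The bounds valid for every $M$ come from sliding the string along itself. The velocity of this motion is $\partial_xX$, which is not square integrable. We replace it by a square integrable vector field whose divergence can be computed exactly (Proposition \ref{slide}). Overstretched strings are controlled by a path space version of the Li--Yau argument \cite{LY}. For the opposite bounds we construct the tube, and a coordinate along it whose gradient is of order $L^{-1/2}$.

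\textbf{Notations}: the constants $c,C>0$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $M$, its covers and the order of the moment considered. We write $\|\cdot\|_p$ for $L^p$-norms of random variables or vectors, and $\|\cdot\|=\|\cdot\|_2$. Covers are connected and Galois, and $\rho$ is the length distance on $M$ or on a cover. A lift of a path $\gamma$ is again denoted by $\gamma$.

Section 2 constructs the process and gives a variational formula for its displacement. Section 3 treats general manifolds, and Section 4 entangling ones.

\section{The string with free ends}

Let $M$ be a compact connected Riemannian manifold of dimension $n$ with smooth, possibly empty, boundary. Let $\varphi$ be the positive Dirichlet ground state, $\frac12\Delta\varphi=-\lambda_0\varphi$, normalized so that $m=\varphi^2\,\mathrm{vol}$ is a probability measure. Let $\mu$ be the law of the stationary diffusion $(\gamma_x)_{x\in\R}$ generated by
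$$\LL=\tfrac12\Delta+\<\nabla\log\varphi,\nabla\cdot\>,$$
and let $\F_x=\sigma(\gamma_y:y\le x)$. If $\partial M=\emptyset$, this is Brownian motion. In general its law on $[-L,L]$ is Wiener measure restricted to the paths avoiding $\partial M$, with the weight $\varphi(\gamma_{-L})\varphi(\gamma_L)$ at the ends.

We use some standard consequences of boundary regularity and the Hopf lemma (cf.\ \cite{DS}). The diffusion does not reach $\partial M$. We have $\nabla\varphi\ne0$ on $\partial M$, so a smooth function vanishing on $\partial M$ is $\varphi$ times a function smooth up to the boundary. On each cover, the transition density with respect to $m$ is continuous and positive up to the boundary. In particular it is bounded on $M$ at time $1$, and there is $\lambda_1>0$ such that
\begin{equation}\label{mix}
|\mathrm{Corr}(F,G)|\le e^{-\lambda_1s}
\end{equation}
whenever $F$ and $G$ depend on $\gamma$ over two intervals at distance $s$.

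For $1\le L\le\infty$ put $I=[-L,L]\cap\R$. Let $\A_L$ be the linear span of the \emph{exponentials}
\begin{equation}\label{exp}
F(\gamma)=\exp\int V_x(\gamma_x)\dd x,\qquad V\in C_c^\infty((-L,L)\times M),
\end{equation}
and $\A=\A_\infty$. The gradient of \eqref{exp} is $DF(x)=F\nabla V_x(\gamma_x)$. It lies in the space $\HH$ of square integrable vector fields along $\gamma$. Put $\E_L(F,G)=\frac12\mu\<DF,DG\>_\HH$.

\begin{thm}\label{T2}
The form $(\E_L,\A_L)$ is closable in $L^2(C(I;M),\mu)$, and its closure is a Dirichlet form. The stationary Markov process $X$ associated with its semigroup $P_t$ has a jointly continuous version. On any cover, the continuous lift of $X$ satisfies
\begin{equation}\label{holder}
\|\rho(X_t(x),X_0(x))\|_p\lesssim t^{1/4},\qquad t\le1,\ x\in I,\ p<\infty.
\end{equation}
\end{thm}

\begin{Remark}
By polynomial approximation, $\D(\E_L)$ contains the cylinder functions of \cite{RWZZ,CWZZ}, which in turn include $\A_L$. So for $\partial M=\emptyset$ this is their form on the free path space, with the normalized volume as initial law, and $X$ is their process in equilibrium.
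\end{Remark}

\subsection{Integration by parts}

We identify the tangent spaces along $\gamma$ by stochastic parallel transport, and write $\dd B$ for the martingale part of $\dd\gamma$. Put $\RR=\frac12\Ric-\Hess\log\varphi$. By the formulas of It\^o and Bochner,
\begin{equation}\label{boch}
\dd(\nabla f(\gamma_y))=\Hess f\,\dd B_y+(\nabla\LL f+\RR\nabla f)\dd y.
\end{equation}
Since $\RR\ge-C/\varphi$, we can fix a positive multiple $\kappa$ of $1/\varphi$ with $\RR+\kappa\ge1$. Define $Q_{x,y}:T_{\gamma_y}M\to T_{\gamma_x}M$ by
$$Q_{x,x}=\mathrm{Id},\qquad\partial_yQ_{x,y}=-Q_{x,y}(\RR+\kappa)(\gamma_y),\qquad Q_{y,x}=Q_{x,y}^*\qquad(y\ge x).$$
Then $|Q_{x,y}|\le e^{-|x-y|}$. The reversal $\gamma\mapsto\gamma_{-\cdot}$ preserves $\mu$ and parallel transport, and $Q_{y,x}$ solves the same equation for the reversed path. Set
$$b_x^+=\int_x^\infty\kappa(\gamma_y)Q_{x,y}\dd B_y,\qquad D_x^+F=\int_x^\infty Q_{x,y}DF(y)\dd y.$$
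A superscript $-$ denotes the same object built from the path run backwards from $x$; for instance $D_x^-F=\int_{-\infty}^xQ_{x,y}DF(y)\dd y$. Young's inequality gives $|D^\pm F|_\HH\le|DF|_\HH$. Our substitute for $\partial_x\gamma$ is
$$b_x=\tfrac12(b_x^+-b_x^-).$$

\begin{lem}\label{mom}
Let $2\le p<\infty$.
\begin{itemize}
\item[(1)] Let $f$ be a smooth function on a cover, with bounded first and second derivatives. Then $\|f(\gamma_x)-f(\gamma_0)\|_p\le C_f\sqrt x$ for $0\le x\le1$, and the oscillation of $f(\gamma)$ on $[0,1]$ has exponential moments of all orders, uniformly in the starting point.
\item[(2)] We have $\|b_x^\pm\|_p\lesssim1$. If $\xi_x\in T_{\gamma_x}M$ is adapted and vanishes for $x$ outside a bounded interval, then
\begin{equation}\label{bdg}
\Big\|\int\<\xi_x,b_x^+\>\dd x\Big\|_p^2\lesssim\int\|\xi_x\|_{2p}^2\dd x.
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
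We have $\LL\varphi=-\lambda_0\varphi+|\nabla\varphi|^2/\varphi\ge c/\varphi-C$. By It\^o's formula, $\int_0^1\varphi(\gamma_x)^{-1}\dd x$ is at most a constant plus a martingale with bounded bracket. As $|\LL f|\le C_f/\varphi$, this gives the exponential moments.

Next, $\LL\log\varphi=-\lambda_0+\frac12|\nabla\log\varphi|^2$. Put $S=\int_0^1|\nabla\log\varphi|^2(\gamma_x)\dd x$, and apply It\^o's formula until this integral reaches $k$. We find that $S\wedge k$ is at most $C-2\log\varphi(\gamma_0)$ plus a martingale with bracket $4(S\wedge k)$. Hence $\|S\wedge k\|_p\lesssim1+\|S\wedge k\|_p^{1/2}$, and $S\in L^p$. Since $\kappa^2\lesssim1+|\nabla\log\varphi|^2$, the variables $S_k=\int_{k-1}^k\kappa(\gamma_x)^2\dd x$ have all moments. The rest of (1) follows by Cauchy--Schwarz, and the bound on $b^\pm$ by the Burkholder--Davis--Gundy inequality.

Finally put $\zeta_k=\int_{-\infty}^ke^{x-k}|\xi_x|\dd x$. By the stochastic Fubini theorem, $\int\<\xi_x,b_x^+\>\dd x$ is an It\^o integral with bracket at most $e^2\sum_kS_k\zeta_k^2$. So the left side of \eqref{bdg} is $\lesssim\sum_k\|\zeta_k\|_{2p}^2\lesssim\int\|\xi_x\|_{2p}^2\dd x$.
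\end{proof}

Split an exponential as $F=F_x^-F_x^+$ by cutting the integral at $x$, and put $\psi_x^\pm(z)=\mu[F_x^\pm\,|\,\gamma_x=z]$. Then
\begin{equation}\label{fk}
\mp\partial_x\psi^\pm=(\LL+V)\psi^\pm,
\end{equation}
and $\psi_x^\pm=1$ when $\pm x$ is large. These functions are smooth up to the boundary, since $\varphi\psi^\pm$ solve Dirichlet heat equations with smooth potentials. The next lemma is a version of the formulas of Bismut and Driver \cite{Bis,Dri}.

\begin{lem}
If $h$ is a Lipschitz function on $[x,\infty)$, then
\begin{equation}\label{bis}
h(x)\nabla\psi_x^+(\gamma_x)=\mu\Big[F_x^+\int_x^\infty Q_{x,y}\big(h\nabla V_y\,\dd y+(\kappa h-h')\dd B_y\big)\Big|\F_x\Big].
\end{equation}
In particular, if $h(x)=0$, $F\in\A$, and $\xi\in T_{\gamma_x}M$ is bounded and $\F_x$-measurable, then
\begin{equation}\label{ibp}
\mu\Big\<\xi,\int_x^\infty hQ_{x,y}DF(y)\dd y\Big\>=\mu\Big[F\Big\<\xi,\int_x^\infty(h'-\kappa h)Q_{x,y}\dd B_y\Big\>\Big].
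\end{equation}
\end{lem}

\begin{proof}
For $y\ge x$ let $N_y=\mu[F_x^+|\F_y]=e^{\int_x^yV}\psi_y^+(\gamma_y)$ and $H_y=e^{\int_x^yV}\nabla\psi_y^+(\gamma_y)$. Both are bounded, and $\dd N=\<H,\dd B\>$. By \eqref{boch} and \eqref{fk}, the drift of $H$ is $\RR H-N\nabla V$. So the drift of $h(y)Q_{x,y}H_y$ is $Q_{x,y}((h'-\kappa h)H-hN\nabla V)$. Integrate over $[x,\infty)$, condition on $\F_x$, and use the It\^o isometry for the term containing $H$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T2}.}
Suppose $F_k\to0$ and $DF_k\to\eta$ in $L^2$. Apply \eqref{ibp} to $F_kG$, with $G\in\A_L$, $x\in I$, $\xi$ a function of $\gamma_x$, and $h$ compactly supported in $I$. In the limit, $\int hQ_{x,y}\eta(y)\dd y=0$ a.s. As $Q_{x,y}$ is invertible, $\eta=0$. Thus the form is closable, and the chain rule makes its closure a Dirichlet form.

If $F\in\D(\E_L)$ is bounded and $|DF|_\HH\le K$, differentiation of $\|e^{-\lambda F}P_te^{\lambda F}\|^2$ in $t$ gives Davies' bound $\EE e^{\lambda(F(X_t)-F(X_0))}\le e^{\lambda^2K^2t/2}$. Embed $M$ in a Euclidean space, and let $F$ be the average of a coordinate over an interval of length $\sqrt t$ containing $x$. Then $K\lesssim t^{-1/4}$, and Lemma \ref{mom}(1) gives \eqref{holder} on $M$. Kolmogorov's criterion gives joint continuity, and shows that the $\frac15$-H\"older constant $U$ of $X_\cdot(x)$ on $[0,1]$ has all moments. Lifting preserves distances along curves of small diameter. Subdividing $[0,t]$ if $Ut^{1/5}$ is not small, we see that the distance on the cover exceeds that on $M$ by at most $CU^5t$.
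\hfill$\square$

\medskip
Our test functions depend on lifted paths. A \emph{multiple integral} is an expression $\int g(x_1,\dots,x_k,\gamma_{x_1},\dots,\gamma_{x_k})\dd x$ over a product of compact subintervals of $I$, with $g$ smooth. Call a function of $\gamma|_J\in C(J;M)$, with $J\subset I$ a compact interval, \emph{regular} if near each path it is a smooth function of finitely many multiple integrals of a continuously chosen lift to a cover. The chain rule defines its gradient.

\begin{lem}\label{dom}
If $F$ is regular, $F\in L^4(\mu)$ and $|DF|_\HH\in L^2(\mu)$, then $F\in\D(\E_L)$, with gradient $DF$.
\end{lem}

\begin{proof}
Smooth functions of multiple integrals on $M$ belong to $\D(\E_L)$: approximate $g$ in $C^1$ by sums of products. Near each path $F$ equals such a function, as one sees by cutting $J$ into intervals on which the path stays in an evenly covered ball. Using the embedding of $M$, put
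$$N=\iint_{J^2}|\gamma_x-\gamma_y|^8|x-y|^{-3}\dd x\dd y.$$
Smoothing the kernel and using Lemma \ref{mom}(1), we get $N\in\D(\E_L)$ and $|DN|_\HH\in L^4$. The set $K=\{N\le2R\}$ is compact by the Sobolev embedding. Single integrals separate its points, so they generate its topology. Hence there are finitely many smooth functions $\chi_i$ of single integrals, summing to $1$ near $K$, such that near $K\cap\operatorname{supp}\chi_i$ the function $F$ equals a smooth function $F_i$ of multiple integrals on $M$. Let $\zeta$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Then $\zeta(N/R)F=\zeta(N/R)\sum\chi_iF_i$ belongs to $\D(\E_L)$, with gradient $\zeta(N/R)DF+R^{-1}\zeta'(N/R)F\,DN$. Let $R\to\infty$.
\end{proof}

\subsection{A variational formula for the displacement}

Let $\hat M$ be a $\Z^d$-cover of $M$, $d\ge1$. Lift $X$ to $\hat M$ and put
$$\msd_L(t)=\EE\,\rho(X_t(0),X_0(0))^2.$$
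There is a smooth map $\mathbf A:\hat M\to\R^d$ with $\mathbf A(z+k)=\mathbf A(z)+k$ and $\LL\mathbf A=0$. Indeed, take any smooth equivariant $\mathbf A_0$. The function $\varphi\LL\mathbf A_0$ is smooth on $M$ and orthogonal to $\varphi$, so the Dirichlet problem $(\frac12\Delta+\lambda_0)u=-\varphi\LL\mathbf A_0$ is solvable, and $\mathbf A=\mathbf A_0+u/\varphi$ works. By periodicity,
\begin{equation}\label{qi}
|\mathbf A(z)-\mathbf A(z')|\lesssim\rho(z,z')\lesssim1+|\mathbf A(z)-\mathbf A(z')|.
\end{equation}
Let $A$ be any component of $\mathbf A$. Then $\alpha=\nabla A$ is a vector field on $M$, not identically zero. Put $\Phi=\int_{-1/2}^{1/2}A(\gamma_x)\dd x$, with $D\Phi(x)=\alpha(\gamma_x)1_{|x|\le1/2}$, and
$$K_L(t)=\inf\big\{\|\Psi-A(\gamma_0)\|^2+t\|D\Psi\|^2:\ \Psi\in\Phi+\D(\E_L)\big\}.$$
Here $\Psi-A(\gamma_0)$ and $D\Psi$ do not depend on the lift. The following estimate is in the spirit of Kipnis and Varadhan \cite{KV}.

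\begin{prp}\label{var}
For all $t>0$, $\ \frac12K_L(t)\le\EE|A(X_t(0))-A(X_0(0))|^2\le5K_L(t)$.
\end{prp}

\begin{proof}
Write $[\Psi]_t=\Psi(X_t)-\Psi(X_0)$.

{\bf Step (i)} We claim that
\begin{equation}\label{short}
\lim_{\delta\downarrow0}\delta^{-1}\EE[\Psi]_\delta^2=\|D\Psi\|^2,\qquad\Psi\in\Phi+\D(\E_L).
\end{equation}
For bounded $f,g\in\D(\E_L)$ we have
$$\delta^{-1}\EE\big(g(X_0)[f]_\delta^2\big)\to2\E_L(gf,f)-\E_L(g,f^2)=\mu(g|Df|_\HH^2).$$
The functions $f_1=\cos2\pi\Phi$ and $f_2=\sin2\pi\Phi$ are regular, and
$$2\pi[\Phi]_\delta=f_1(X_0)[f_2]_\delta-f_2(X_0)[f_1]_\delta+O(|[\Phi]_\delta|^3).$$
By \eqref{holder}, the error is $O(\delta^{3/4})$ in $L^2$. Polarization gives \eqref{short} when $\Psi-\Phi$ is bounded. The general case follows since $\EE[f]_\delta^2\le\delta\|Df\|^2$.

{\bf Step (ii)} For $\Psi\in\Phi+L^2(\mu)$ put $u_t(X_0)=\EE([\Psi]_t|X_0)$. Reversibility gives $\EE([\Psi]_t|X_t)=-u_t(X_t)$. Let $\delta=t/N$, $u=u_\delta$ and $S=\sum_{k=0}^{N-1}P_\delta^k$. By the Markov property, $u_t=Su$ and
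$$\EE[\Psi]_t^2=N\EE[\Psi]_\delta^2-2\sum_{k=1}^{N-1}(N-k)\,\mu(uP_\delta^{k-1}u).$$
Since $P_\delta$ is positive semidefinite,
\begin{equation}\label{two}
N\big(\EE[\Psi]_\delta^2-2\mu(uSu)\big)\le\EE[\Psi]_t^2\le N\EE[\Psi]_\delta^2.
\end{equation}
With \eqref{short}, this gives $\EE[\Psi]_t^2\le t\|D\Psi\|^2$ on $\Phi+\D(\E_L)$, and the upper bound follows.

Now take $\Psi=A(\gamma_0)$ and $\Psi'=\Psi+u_t$. As $(1-P_\delta)S\le1$, \eqref{two} gives
$$\EE[\Psi']_\delta^2=\EE[\Psi]_\delta^2-4\mu(uSu)+2\mu\big(Su\,(1-P_\delta)Su\big)\le N^{-1}\EE[\Psi]_t^2.$$
Thus $\delta^{-1}\EE[\Psi'-\Phi]_\delta^2$ stays bounded as $N\to\infty$, so $\Psi'-\Phi\in\D(\E_L)$. By \eqref{short}, $t\|D\Psi'\|^2\le\EE[\Psi]_t^2$. Also $\|u_t\|^2\le\EE[\Psi]_t^2$, which proves the lower bound.
\end{proof}

\section{The case of a general manifold}

\begin{thm}\label{T31}
For every $\Z^d$-cover of $M$, every $t>0$ and $1\le L\le\infty$, we have $\msd_L(t)\gtrsim\Lambda_L(t)$.
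\end{thm}

For $L<\infty$, let $C_P(L)$ and $C_{LS}(L)$ be the best constants in
$$\Var(F)\le C_P(L)\E_L(F,F),\qquad\Ent(F^2)\le C_{LS}(L)\E_L(F,F),$$
where variance and entropy refer to $\mu$. We also measure relaxation by
$$\Theta_L(t)=\sup\{\Var(P_tF):\|F\|_4\le1\}.$$

\begin{thm}\label{T32}
Let $1\le L<\infty$.
\begin{itemize}
\item[(1)] For every $M$ and $t>0$, $\ \Theta_L(t)\lesssim(L^3/t)^{1/2}$.
\item[(2)] If $\partial M=\emptyset$, then $C_P(L)\lesssim L^3$ and $C_{LS}(L)\lesssim L^4$.
\end{itemize}
\end{thm}

\subsection{Sliding the string along itself}

Let $\theta_s\gamma=\gamma_{\cdot+s}$. For a Lipschitz function $w$ with $w'$ of compact support, define
\begin{align*}
Y_w(y)&=w(y)b_y+\frac12\int_y^\infty w'(x)Q_{y,x}b_x^+\dd x+\frac12\int_{-\infty}^yw'(x)Q_{y,x}b_x^-\dd x,\\
q_w&=-\frac12\int w'(x)\<b_x^-,b_x^+\>\dd x.
\end{align*}
Put $v_x=\int_x^\infty(1-(y-x)\kappa(\gamma_y))Q_{x,y}\dd B_y$. For an exponential $F$, let
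$$e_x(F)=\int\psi_x^-\LL\psi_x^+\dd m=-\frac12\int\<\nabla\psi_x^-,\nabla\psi_x^+\>\dd m.$$
For a linear combination of exponentials, $e_x$ is the same linear combination. It vanishes for large $|x|$.

\begin{prp}\label{slide}
For $F,G\in\A$,
\begin{align}
\frac{\dd}{\dd s}\Big|_{s=0}\mu(G\,F\circ\theta_s)&=\mu\big(G\<DF,b\>_\HH\big)+\tfrac12\mu\<DF,D^+G-D^-G\>_\HH,\label{shift}\\
\mu\<DF,Y_w\>_\HH&=\mu(Fq_w),\label{noe}\\
\int e_x(F)\dd x&=\mu\int\<DF(x),xb_x-\tfrac12v_x\>\dd x.\label{vir}
\end{align}
\end{prp}

\begin{proof}
By linearity we may take $F$ and $G$ to be exponentials. Put $a_x^\pm=F^{-1}D_x^\pm F$. Then $\partial_xa^\pm=\pm((\RR+\kappa)a^\pm-\nabla V)$. Since $\RR$ is symmetric,
\begin{equation}\label{aa}
\partial_x\<a_x^-,a_x^+\>=\<\nabla V_x,a_x^+-a_x^-\>.
\end{equation}
Moreover $\<a_x^-,a_x^+\>=0$ for large $|x|$. Formula \eqref{bis} with $h=1$ and its reversal read
$$\nabla\psi_x^\pm(\gamma_x)=\mu[F_x^\pm(a_x^\pm+b_x^\pm)\,|\,\gamma_x].$$
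Past and future are independent given $\gamma_x$. Therefore
\begin{equation}\label{ex}
-2e_x(F)=\mu\big(F\<a_x^-+b_x^-,a_x^++b_x^+\>\big),
\end{equation}
and, for smooth $g$ on $M$,
\begin{equation}\label{cur}
\begin{aligned}
j_x(g)&:=\int g(\psi_x^+\LL\psi_x^--\psi_x^-\LL\psi_x^+)\dd m
=\frac12\int\<\nabla g,\psi_x^-\nabla\psi_x^+-\psi_x^+\nabla\psi_x^-\>\dd m\\
&=\mu\big(F\<\nabla g(\gamma_x),b_x+\tfrac12(a_x^+-a_x^-)\>\big).
\end{aligned}
\end{equation}
There are no boundary terms because $\varphi$ vanishes on $\partial M$. From \eqref{fk} we obtain
\begin{equation}\label{cons}
\int g\,\partial_x(\psi_x^-\psi_x^+)\dd m=j_x(g),\qquad\partial_xe_x(F)=-j_x(V_x).
\end{equation}

To prove \eqref{shift}, form $\psi^\pm$ and $j$ for the exponential $FG$, keeping $V$ for the potential of $F$. The left side of \eqref{shift} is
$$-\iint(\partial_xV_x)\psi_x^-\psi_x^+\dd m\,\dd x=\int j_x(V_x)\dd x.$$
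Insert \eqref{cur}. The vectors $a^\pm$ for $FG$ are the sums of those for $F$ and for $G$, and the part coming from $F$ integrates to zero by \eqref{aa}. What remains is \eqref{shift}.

Next, by \eqref{ex},
$$T_x:=\mu\big(F\<b_x^-,b_x^+\>+\<D_x^-F,b_x^+\>+\<D_x^+F,b_x^-\>\big)=-2e_x(F)-\mu\big(F\<a_x^-,a_x^+\>\big).$$
So $T$ has compact support, and \eqref{aa}, \eqref{cur} and \eqref{cons} give $\partial_xT_x=2\mu\<DF(x),b_x\>$. Multiplying by $w$ and integrating by parts gives \eqref{noe}.

Finally, the same three identities give
$$\int e_x(F)\dd x=\int xj_x(V_x)\dd x=\mu\int\<DF(x),xb_x\>\dd x-\frac12\mu\Big(F\int\<a_x^-,a_x^+\>\dd x\Big).$$
By Fubini's theorem and the multiplicativity of $Q$,
$$F\int\<a_x^-,a_x^+\>\dd x=\int\Big\<\nabla V_x,\int_x^\infty(y-x)Q_{x,y}DF(y)\dd y\Big\>\dd x.$$
By \eqref{ibp} with $h(y)=y-x$, its expectation is $\mu\<DF,v\>_\HH$. This proves \eqref{vir}.
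\end{proof}

\subsection{The displacement}

\noindent{\bf Proof of Theorem \ref{T31}.}
By \eqref{qi} and Proposition \ref{var}, it suffices to prove $K_L\gtrsim\Lambda_L$. By density we consider $\Psi=\Phi+f$ with $f\in\A_L$, and write $\eta=D\Psi$. For $s\ge0$ let $k(s)=\mu\<\alpha(\gamma_0),Q_{0,s}\alpha(\gamma_s)\>$. Then $k(0)>0$ and $|k(s)|\lesssim e^{-s}$. Since $\LL A=0$, \eqref{boch} gives
\begin{equation}\label{kp}
k'(s)=-\mu\big(\kappa(\gamma_s)\<\alpha(\gamma_0),Q_{0,s}\alpha(\gamma_s)\>\big).
\end{equation}

{\bf Step (i)} Let $t\le1$. Fix $\delta_0\in(0,1)$ with $k\ge k(0)/2$ on $[0,\delta_0]$, and put $\delta=\delta_0\sqrt t$. Formula \eqref{ibp} extends to $\D(\E_L)$. Apply it with $x=-\delta$, $\xi=\alpha(\gamma_{-\delta})$ and $h(y)=(1-|y|/\delta)_+$ to the function $\frac1{2\varepsilon}\int_{-\varepsilon}^\varepsilon A(\gamma_y)\dd y-\Psi$, and let $\varepsilon\to0$. Since $\kappa\in L^2(m)$, we get
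$$k(\delta)\lesssim\delta^{1/2}\|\eta\|+\delta^{-1/2}\|\Psi-A(\gamma_0)\|.$$
Hence $K_L(t)\gtrsim\sqrt t$. By monotonicity, $K_L(t)\gtrsim1$ for $t\ge1$.

For $t\ge1$ we have $\Lambda_L(t)=\max\{t^{1/4},(t/L)^{1/2},t/L^2\}$, and $\|\Phi-A(\gamma_0)\|\lesssim1$. So it remains to bound each of these three quantities by $C(1+\|f\|^2+t\|\eta\|^2)$.

{\bf Step (ii)} Let $w_r$ equal $1$ on $[-r,r]$, vanish outside $[-2r,2r]$, and be linear in between. For large $r$ consider the regular function
$$G=-\int w_r'(x)A(\gamma_x)\dd x=\int w_r(x)\<\alpha(\gamma_x),\dd B_x\>.$$
Its gradient is $-w_r'\alpha$. By \eqref{bdg} and its reversal,
\begin{equation}\label{G}
\|G\|_4\lesssim r^{1/2},\qquad\|\<DG,b\>_\HH\|\lesssim r^{-1/2}.
\end{equation}
For $|x|\le\frac12$, the It\^o isometry and \eqref{kp} give
$$\mu\big(G\<\alpha(\gamma_x),b_x^+\>\big)=-\int_x^\infty w_r(y)k'(y-x)\dd y=k(0)+O(1/r).$$
As $G$ is odd under reversal, it follows that $\mu(G\<D\Phi,b\>_\HH)=k(0)+O(1/r)$. Identity \eqref{noe} extends to $\D(\E_\ell)$ for every finite $\ell$. Applied to $fG$, it gives
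\begin{equation}\label{test}
\mu\big(G\<D\Phi,Y_w\>_\HH\big)=\mu\big(G\<\eta,Y_w\>_\HH\big)+\mu\big(f(\<DG,Y_w\>_\HH-Gq_w)\big).
\end{equation}

Take first $w=w_{r^2}$. By Lemma \ref{mom}(2), $\|Y_w(y)-w(y)b_y\|_4\lesssim r^{-2}$, with exponential decay for $|y|\ge2r^2$, so that $\||Y_w|_\HH\|_4\lesssim r$. Since $b^-$ is adapted, \eqref{bdg} gives $\|q_w\|_4\lesssim r^{-1}$. For large $r$, \eqref{G} and \eqref{test} therefore give
$$1\lesssim r^{3/2}\|\eta\|+r^{-1/2}\|f\|.$$
With $r=t^{1/4}$ this bounds the first quantity; if this $r$ is not large, the bound is trivial.

{\bf Step (iii)} Now let $L<\infty$ and $w=1$, so that $Y_w=b$ and $q_w=0$. For large $r$,
\begin{equation}\label{w1}
1\lesssim|\mu(G\<\eta,b\>_\HH)|+r^{-1/2}\|f\|.
\end{equation}
Since $\eta$ is supported in $I$, the first term is $\lesssim(rL)^{1/2}\|\eta\|$. The choice $r=(t/L)^{1/2}$ bounds the second quantity.

For the third, split the It\^o integral $G$ into its parts $G_-,G_I,G_+$ over $(-\infty,-L]$, $I$ and $[L,\infty)$. The part $G_I$ contributes $O(L\|\eta\|)$ to \eqref{w1}. For $x\in I$ we have $\mu[G_+b_x^-|\F_L]=0$, and the It\^o isometry gives $\|\mu[G_+b_x^+|\F_L]\|\lesssim e^{x-L}$. As $\eta$ depends only on $\gamma|_I$, the part $G_+$ contributes $O(\|\eta\|)$. So does $G_-$, by reversal. Letting $r\to\infty$ in \eqref{w1}, we obtain $\|\eta\|\gtrsim1/L$.
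\hfill$\square$

\subsection{Functional inequalities}

The next lemma expresses that an overstretched string retracts in time $L^2$. Its proof combines \eqref{vir} with F\"ollmer's formula for the entropy \cite{Fol} and, as in \cite{LY}, the inequality $(\operatorname{tr}Z)^2\le n|Z|^2$.

\begin{lem}\label{def}
Suppose $\partial M=\emptyset$ and $L<\infty$. For $G\in\A_L$,
$$\Ent(G^2)+\mu\Big(G^2\int_I|b_x|^2\dd x\Big)\lesssim L\|G\|^2+L^2\|DG\|^2.$$
\end{lem}

\begin{proof}
Here $\kappa$ is constant and $\RR$ is bounded. Let $F=(G^2+\varepsilon)/(\|G\|^2+\varepsilon)$, $\nu=F\mu$ and $J=\mu(|DF|_\HH^2/F)$. Write $F=\sum c_iF_i$ with exponentials $F_i$, and let $N_x(z)=\sum c_iF_{i,x}^-\psi_{i,x}^+(z)$. Then $N_x(\gamma_x)=\mu[F|\F_x]$ is bounded away from $0$. For $x\in I'=[-L-1,L]$ define the bounded processes
$$u_x=\nabla\log N_x(\gamma_x),\qquad Z_x=\Hess\log N_x(\gamma_x),\qquad f_x=\frac{\mu[DF(x)|\F_x]}{N_x(\gamma_x)},$$
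and put $\mathcal I=\nu\int_{I'}|u_x|^2\dd x$. Note that $u_L=0$, and that $\nu\int|f_x|^2\dd x\le J$ by Cauchy--Schwarz.

By Girsanov's theorem, $\dd B=u\,\dd x+\dd W$ with $W$ a $\nu$-Brownian motion, where $u_x=0$ for $x\ge L$. Moreover $\Ent(F)=\Ent(\mu[F|\F_{-L-1}])+\frac12\mathcal I$. The first term is $O(1)$, because the heat kernel is bounded at time $1$. Substituting $\dd B=u\,\dd x+\dd W$ and using Young's inequality, we get $\nu\int_I(|b_x^+|^2+|v_x|^2)\dd x\lesssim L+\Ent(F)$. By reversal the same holds for $b^-$. Thus
\begin{equation}\label{ent}
\Ent(F)+\nu\int_I(|b_x|^2+|v_x|^2)\dd x\lesssim L+\mathcal I.
\end{equation}
With \eqref{vir}, this gives
\begin{equation}\label{evir}
\Big|\int e_x(F)\dd x\Big|\lesssim LJ^{1/2}(L+\mathcal I)^{1/2}.
\end{equation}

From \eqref{boch}, \eqref{fk} and It\^o's formula for a quotient, $\dd u=Z\,\dd W+(\RR u-f)\dd x$. Hence
$$0=\nu|u_L|^2\ge\nu\int_{I'}\big(|Z|^2+2\<\RR u,u\>-2\<u,f\>\big)\dd x,$$
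and so $\nu\int_{I'}|Z|^2\dd x\lesssim\mathcal I+J$. On the other hand,
$$\nu(\operatorname{tr}Z_x+|u_x|^2)=\mu(\Delta N_x(\gamma_x))=2e_x(F).$$
Integrating over $I'$, outside which $e_x(F)=0$, and using \eqref{evir}, we find
$$\mathcal I\lesssim LJ^{1/2}(L+\mathcal I)^{1/2}+L^{1/2}(\mathcal I+J)^{1/2}.$$
Therefore $\mathcal I\lesssim L+L^2J$. Insert this in \eqref{ent} and let $\varepsilon\to0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T32}.}
Let $F\in\A_L$ and $G_s=F\circ\theta_s-F$. Apply \eqref{shift} to $F\circ\theta_{s'}$ and $G_s$, and integrate over $s'\in[0,s]$. Since $\|DG_s\|\le2\|DF\|$,
\begin{equation}\label{Gs}
\|G_s\|^2\le s\|DF\|\Big[\mu\Big(G_s^2\int_{-L}^{L+s}|b_x|^2\dd x\Big)^{1/2}+2\|DF\|\Big].
\end{equation}
Let $N=\lceil2L\rceil+1$. By \eqref{mix}, $\Var(F)\lesssim\|G_N\|^2$.

{\bf Step (1)} Take $s=N$ in \eqref{Gs}. H\"older's inequality and Lemma \ref{mom}(2) give
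$$\Var(F)\lesssim L^{3/2}\|DF\|\,\|F\|_4+L\|DF\|^2.$$
By truncation and approximation this extends to $\D(\E_L)\cap L^4$. Apply it to $P_tF$, using $\|P_tF\|_4\le\|F\|_4$ and $\|DP_tF\|\le t^{-1/2}\|F\|$. This proves (1) for $t\ge L^3$. For smaller $t$ use $\Theta_L\le1$.

{\bf Step (2)} Take $s=1$ in \eqref{Gs}, and apply Lemma \ref{def} to $G_1\in\A_{L+1}$. We obtain
$$\|G_1\|^2\lesssim\|DF\|\big(L^{1/2}\|G_1\|+L\|DF\|\big),$$
so that $\|G_1\|^2\lesssim L\|DF\|^2$. By stationarity $\|G_N\|\le N\|G_1\|$. Hence $\Var(F)\lesssim L^3\|DF\|^2$. Rothaus' inequality \cite{Rot} and Lemma \ref{def} now give
$$\Ent(F^2)\le\Ent\big((F-\mu F)^2\big)+2\Var(F)\lesssim L\Var(F)+L^2\|DF\|^2\lesssim L^4\|DF\|^2.$$
Both inequalities extend to $\D(\E_L)$ by density.
\hfill$\square$

\section{The case of an entangling manifold}

\begin{thm}[Reptation]\label{T4}\
\begin{itemize}
\item[(1)] If $\hat M$ is entangling, then $\msd_L(t)\asymp\Lambda_L(t)$ for all $t>0$ and $1\le L\le\infty$.
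\item[(2)] If $M$ is entangling and $1\le L<\infty$, then
$$\Theta_L(cL^3)\ge c,\qquad C_P(L)\gtrsim L^3,\qquad C_{LS}(L)\gtrsim L^4.$$
If also $\partial M=\emptyset$, then $C_P(L)\asymp L^3$ and $C_{LS}(L)\asymp L^4$.
\end{itemize}
\end{thm}

\begin{Remark}
When $\partial M\ne\emptyset$, the relaxation time is of order $L^3$ in the sense of $\Theta_L$. We do not prove upper bounds on $C_P$ and $C_{LS}$ in that case, since Lemma \ref{def} uses the boundedness of $\kappa$.
\end{Remark}

\subsection{The tube}

Paths are now lifted to $\tilde M$, with deck group $\Gamma$, and we fix $o\in\tilde M$. The space $(\tilde M,\rho)$ is geodesic and Gromov hyperbolic; see \cite{BH} for this and for the Morse lemma. We write $[z,z']$ for a geodesic segment.

Let $d_\Gamma$ be the Green metric of a simple random walk on $\Gamma$. We use the following facts, collected in \cite[Section 6]{NS}. The metric $d_\Gamma$ is left invariant and quasi-isometric to the word metric. It is additive along word geodesics up to a bounded error (Ancona). By Gou\"ezel's inequality \cite{Gou},
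$$|d_\Gamma(g,k)+d_\Gamma(g',k')-d_\Gamma(g,k')-d_\Gamma(g',k)|\le Ce^{-cR}$$
if the word geodesics $[g,g']$ and $[k,k']$ are at distance at least $R\ge R_0$.

Take $0\le\chi\in C_c^\infty(\tilde M)$ with $\sum_g\chi(g^{-1}\cdot)=1$, and put
$$\sigma(z,z')=\sum_{g,k\in\Gamma}\chi(g^{-1}z)\chi(k^{-1}z')d_\Gamma(g,k).$$
This function is smooth, symmetric and $\Gamma$-invariant, with bounded first and second derivatives. The facts above and the Morse lemma give
\begin{gather}
1+\sigma\asymp1+\rho,\qquad|\nabla_z\nabla_{z'}\sigma(z,z')|\lesssim e^{-c\rho(z,z')},\label{s1}\\
\sigma(z,p)+\sigma(p,z')=\sigma(z,z')+O(1)\quad\text{for }p\in[z,z'].\label{s2}
\end{gather}
If $p$ is arbitrary and $p'$ is a nearest point on $[z,z']$, then $[z,p]$ and $[p,z']$ pass within $O(1)$ of $p'$. Hence
\begin{equation}\label{beta}
\beta(z,z';p):=\sigma(z,p)+\sigma(p,z')-\sigma(z,z')=2\sigma(p,p')+O(1).
\end{equation}

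For $\ell\ge1$ let $\G_\ell$ be the event that
$$C_0^{-1}|x-y|-\ell^{1/4}\le\rho(\gamma_x,\gamma_y)\le C_0|x-y|+\ell^{1/4}\quad\text{for all }x,y\in[-\ell,\ell].$$
The next lemma follows arguments of Brooks \cite{Bro} and of Mathieu and Sisto \cite{MS}.

\begin{lem}\label{good}
The following hold if $C_0$ is large.
\begin{itemize}
\item[(1)] The transition density on $\tilde M$ satisfies $\tilde p_s\lesssim e^{-cs}$ for $s\ge1$, and $\mu(\G_\ell^c)\lesssim e^{-c\ell^{1/4}}$.
\item[(2)] On $\G_\ell$, each subpath of $\gamma|_{[-\ell,\ell]}$ is at Hausdorff distance $O(\ell^{1/4})$ from any geodesic joining its ends. In particular, for $-\ell\le x\le x'\le x''\le\ell$,
\begin{equation}\label{add}
\sigma(\gamma_x,\gamma_{x''})=\sigma(\gamma_x,\gamma_{x'})+\sigma(\gamma_{x'},\gamma_{x''})+O(\ell^{1/4}).
\end{equation}
\item[(3)] $\Var\,\sigma(\gamma_0,\gamma_s)\lesssim1+s$ for $s\ge0$.
\end{itemize}
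\end{lem}

\begin{proof}
(1) Let $U$ be a bounded fundamental domain and $S$ a finite generating set. The density $\tilde p_1$ is bounded above, and bounded below on the sets $gU\times gkU$, $k\in S$. So for $f\in L^2(\tilde M,m)$,
$$\iint\tilde p_1(z,z')(f(z)-f(z'))^2\dd m\dd m\gtrsim\sum_{g\in\Gamma,\,k\in S}\big(\|f\|_{L^2(gU)}-\|f\|_{L^2(gkU)}\big)^2\gtrsim\int f^2\dd m.$$
The last step is Kesten's criterion for the non-amenable group $\Gamma$. Thus the semigroup decays exponentially on $L^2(\tilde M,m)$, and $\tilde p_s\lesssim e^{-cs}$. Volumes grow at most exponentially, so $\mu(\rho(\gamma_0,\gamma_s)\le2s/C_0)\lesssim e^{-cs}$. By Lemma \ref{mom}(1), applied to $\sigma(z,\cdot)$ when $\gamma_0=z$, the diameter of $\gamma([0,1])$ has exponential moments uniformly in $z$. The Markov property and a union bound over pairs of integers now give the bound on $\mu(\G_\ell^c)$.

(2) Divide both the distance and the parameter by $\ell^{1/4}$. The hyperbolicity constant does not increase, and the path becomes a $(C_0,1)$-quasi-geodesic. Apply the Morse lemma and \eqref{s2}.

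(3) Let $\sd(s)$ be the standard deviation, so that $\sd(s)\lesssim1+s$. Let $s\ge1$ and $s'=s+s^{1/4}$. By (1) and (2), $\sigma(\gamma_0,\gamma_{2s})$ differs from $\sigma(\gamma_0,\gamma_s)+\sigma(\gamma_{s'},\gamma_{s'+s})$ by $O(s^{1/4})$ in $L^2$. The two summands are functions of the projected path, so \eqref{mix} gives $\sd(2s)\le\sqrt2\,\sd(s)+Cs^{1/4}$. Divide by $\sqrt{2s}$ and iterate.
\end{proof}

Put $J_-=[-\ell,-\ell+1]$ and $J_+=[\ell-1,\ell]$. For $p\in\tilde M$ define the following functions of the path:
\begin{align*}
h(p)&=\int_{J_-}\int_{J_+}\beta(\gamma_x,\gamma_y;p)\dd y\dd x,\\
\tau_0(p)&=\frac12\int_{J_-}\sigma(\gamma_x,p)\dd x-\frac12\int_{J_+}\sigma(\gamma_y,p)\dd y,\\
\tau(p)&=\tau_0(p)-\frac1\ell\int_{-\ell/2}^{\ell/2}\tau_0(\gamma_x)\dd x.
\end{align*}
Thus $h(p)$ measures the distance from $p$ to the geodesic joining the ends. The number $\tau(p)$ is the position of $p$ along this geodesic, relative to the centre of mass of the middle half of the path. Both are uniformly Lipschitz in $p$, and always $|Dh(p)|_\HH+|D\tau(p)|_\HH\lesssim1$. By \eqref{add}, on $\G_\ell$,
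\begin{equation}\label{tau}
\tau(\gamma_y)-\tau(\gamma_x)=\sigma(\gamma_x,\gamma_y)+O(\ell^{1/4}),\qquad-\ell\le x\le y\le\ell.
\end{equation}
Since $\tau(\gamma_x)$ has mean zero over $[-\ell/2,\ell/2]$, there is $c_1>0$ such that, on $\G_\ell$ and for large $\ell$,
\begin{equation}\label{far}
\pm\tau(\gamma_{\pm x})\ge10c_1\ell,\qquad3\ell/4\le x\le\ell.
\end{equation}
For a constant $C_1$, define the \emph{tube}
$$T=\{p\in\Gamma o:\ h(p)\le C_1+1,\ |\tau(p)|\le5c_1\ell\}.$$

\begin{lem}\label{tube}
There are $C_1$ and $\ell_0$ such that the following hold on $\G_\ell$ for $\ell\ge\ell_0$.
\begin{itemize}
\item[(1)] Each $p\in T$ is within $O(\ell^{1/4})$ of a point $\gamma_{x(p)}$ with $|x(p)|\le3\ell/4$.
\item[(2)] For $p\in T$, $\ |D\tau(p)|_\HH\lesssim\ell^{-1/2}$ and $|Dh(p)|_\HH\lesssim e^{-c\ell}$.
\item[(3)] If $J\subset[-5c_1\ell,5c_1\ell]$ is an interval with $|J|\ge\sqrt\ell$, then at most $C|J|$ points of $T$ have $\tau(p)\in J$, and at least $c|J|$ of them have $h(p)\le C_1$.
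\end{itemize}
For every path, the points of $T$ number $O(1+\Delta_\ell)$ and lie within $O(1+\Delta_\ell)$ of $\gamma_0$, where $\Delta_\ell=\operatorname{diam}\gamma([-\ell,\ell])$.
\end{lem}

\begin{proof}
Write $z_\pm=\gamma_{\pm\ell}$. On $\G_\ell$ we have $h=\beta(z_-,z_+;\cdot)+O(\ell^{1/4})$. Fix $C_2>0$ such that $h\le C_2\ell^{1/4}$ within distance $\operatorname{diam}M$ of $[z_-,z_+]$. Call $p\in\tilde M$ central if $h(p)\le C_2\ell^{1/4}$ and $|\tau(p)|\le6c_1\ell$. Whatever $C_1$ is, the points of $T$ are central for large $\ell$. By \eqref{beta}, Lemma \ref{good}(2) and \eqref{far}, central points satisfy (1).

Let $p$ be central and $-3\ell/4\le x\le\ell$. We can join $p$ to $\gamma_x$ by a curve of length $O(\ell)$ that stays within $O(\ell^{1/4})$ of $\gamma([-3\ell/4,\ell])$. This curve is at distance at least $c\ell$ from $z_-$. Integrating the second bound in \eqref{s1} along it, we get
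$$\big|\nabla_z\big(\sigma(z,p)-\sigma(z,\gamma_x)\big)\big|\lesssim e^{-c\ell}\qquad\text{if }\rho(z,z_-)\le2\ell^{1/4}.$$
The symmetric statement holds near $z_+$. The path on $J_\pm$ enters $h(p)$ and $\tau(p)$ only through such differences. The remaining part of $D\tau(p)$ is $O(1/\ell)$ on $[-\ell/2,\ell/2]$. This proves (2). It also allows us to replace the path on $J_\pm$ by $z_\pm$: for central $p$,
$$h(p)=\beta(z_-,z_+;p)+O(1),\qquad\tau(p)=\tfrac12\big(\sigma(z_-,p)-\sigma(z_+,p)\big)+\tau_*+O(1),$$
with $\tau_*$ independent of $p$.

Now choose $C_1$ so that $h\le C_1$ at central points within $\operatorname{diam}M$ of $[z_-,z_+]$. By \eqref{beta}, $T$ lies within $O(1)$ of $[z_-,z_+]$. By \eqref{s2}, the function $\frac12(\sigma(z_-,\cdot)-\sigma(z_+,\cdot))$ increases by $\sigma(q,q')+O(1)$ from a point $q$ of this geodesic to a later point $q'$. So the points counted in (3) lie within $O(1)$ of a segment of length $O(|J|)$, which gives the upper bound. By \eqref{far}, every value in $J$ is taken by $\tau$ on $[z_-,z_+]$. Passing to a nearest point of $\Gamma o$ changes $\tau$ by $O(1)$, which gives the lower bound.

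Finally, $\beta$ is bounded below. So for any path, $h(p)\le C_1+1$ forces $p$ to be within $O(1)$ of $[\gamma_x,\gamma_y]$ for at least half of the pairs $(x,y)\in J_-\times J_+$. Counting such $p$ and integrating over the pairs gives the last assertion.
\end{proof}

Let $\zeta,\zeta_1:\R\to[0,1]$ be smooth, with $\zeta=1$ on $[-1,1]$, $\zeta=0$ outside $[-2,2]$, $\zeta_1=1$ on $(-\infty,C_1]$ and $\zeta_1=0$ on $[C_1+1,\infty)$. For $\ell\ge\ell_0$ and $\sqrt\ell\le r\le c_1\ell$, put
$$f_j(p)=\zeta\big(\tau(p)/r-j\big)\,\zeta_1(h(p)),\qquad p\in\Gamma o,\quad j\in\{-3,0,3\}.$$
On $\G_\ell$, the functions $f_j$ and $Df_j$ vanish outside a set of $O(r)$ points of $T$, and
\begin{equation}\label{fj}
\sum_pf_j(p)\asymp\sum_pf_j(p)^2\asymp r,\qquad|Df_j(p)|_\HH\lesssim\frac1{r\sqrt\ell}.
\end{equation}
All the test functions below, and their gradients, are bounded by polynomials in $\ell$ and $\Delta_\ell$. Since $\|\Delta_\ell\|_p\lesssim\ell$, the event $\G_\ell^c$ contributes $O(\ell^{-10})$ to the moments we consider.

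\subsection{The displacement}

\noindent{\bf Proof of Theorem \ref{T4}(1).}
By Theorem \ref{T31}, \eqref{holder}, \eqref{qi} and Proposition \ref{var}, it suffices to prove $K_L(t)\lesssim\Lambda_L(t)$ for $t\ge1$. Lift $A$ to $\tilde M$, and let $\ell\le L$. We average $A$ over a piece of the tube of length $r$:
$$\Psi=\frac{\ell^{-1}\Phi+\sum_pf_0(p)A(p)}{\ell^{-1}+\sum_pf_0(p)},\qquad
D\Psi=\frac{\ell^{-1}D\Phi+\sum_p(A(p)-\Psi)Df_0(p)}{\ell^{-1}+\sum_pf_0(p)}.$$
The sums are locally finite, and $\Psi-\Phi$ does not depend on the lift. So $\Psi-\Phi\in\D(\E_L)$ by Lemma \ref{dom}. On $\G_\ell$ let $\Xi$ be the maximum of $|A(p)-\Phi|$ over $p\in T$ with $|\tau(p)|\le2r$. By \eqref{fj}, on $\G_\ell$,
\begin{equation}\label{psi}
|\Psi-\Phi|\le\Xi,\qquad|D\Psi|_\HH\lesssim\frac{1+\Xi}{r\sqrt\ell}.
\end{equation}

We claim that $\mu(\Xi^2;\G_\ell)\lesssim r$. By \eqref{tau}, on $\G_\ell$,
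$$\tau(\gamma_0)=\frac1\ell\int_0^{\ell/2}\big(\sigma(\gamma_{-x},\gamma_0)-\sigma(\gamma_0,\gamma_x)\big)\dd x+O(\ell^{1/4}).$$
The two terms of the integrand have the same law. So Lemma \ref{good}(3) gives $\|\tau(\gamma_0)1_{\G_\ell}\|\lesssim\sqrt\ell\le r$. Again by \eqref{tau}, the points $p$ in the definition of $\Xi$ satisfy
$$|x(p)|\le R:=C\big(r+|\tau(\gamma_0)|1_{\G_\ell}\big),\qquad\text{and}\quad\|R\|\lesssim r.$$
Let $S(y)=\sup_{|x|\le y}|A(\gamma_x)-A(\gamma_0)|$. By Lemma \ref{tube}(1), $\Xi\lesssim\ell^{1/4}+S(R)$, where $\ell^{1/4}\le\sqrt r$. The process $A(\gamma_x)$ is a martingale in both directions, with bounded rate of quadratic variation, so $\|S(y)\|_8\lesssim\sqrt y$. By the inequalities of H\"older and Chebyshev,
$$\mu(S(R)^2)\lesssim r+\sum_{k\ge0}\mu(R>2^kr)^{3/4}\|S(2^{k+1}r)\|_8^2\lesssim r+r\sum_{k\ge0}2^{-k/2}.$$
This proves the claim. With \eqref{psi}, it gives
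$$K_L(t)\lesssim r+\frac t{r\ell}.$$
Enlarge $\ell_0$ so that $c_1\sqrt{\ell_0}\ge1$, and take $\ell=\min\{L,\sqrt t\}$ and $r=\min\{(t/\ell)^{1/2},c_1\ell\}$. If $\ell\ge\ell_0$, we obtain $K_L(t)\lesssim(t/\ell)^{1/2}+t/\ell^2\lesssim\Lambda_L(t)$. Otherwise $t$ or $L$ is bounded, and the choice $\Psi=\Phi$ gives $K_L(t)\lesssim t\lesssim\Lambda_L(t)$.
\hfill$\square$

\subsection{The relaxation time}

\noindent{\bf Proof of Theorem \ref{T4}(2).}
For bounded $L$ any fixed non-constant element of $\A_1$ gives the lower bounds. So let $L$ be large, $\ell=L$ and $r=c_1L$. Our test functions record which group elements join two distant parts of the tube:
$$F_g=\frac1r\Big(\sum_{k\in\Gamma}f_{-3}(ko)^2f_3(kgo)^2\Big)^{1/2},\qquad g\in\Gamma.$$
They do not depend on the lift. Applying Lemma \ref{dom} to $(\varepsilon+F_g^2)^{1/2}$ and letting $\varepsilon\to0$, we get $F_g\in\D(\E_L)$, and
$$\sum_gF_g^2=\frac1{r^2}\sum_{p,q}f_{-3}(p)^2f_3(q)^2,\qquad
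\sum_g|DF_g|_\HH^2\le\frac1{r^2}\sum_{p,q}\big|D\big(f_{-3}(p)f_3(q)\big)\big|_\HH^2.$$
Hence \eqref{fj} gives
\begin{equation}\label{Fg}
\sum_g\mu(F_g^2;\G_L)\gtrsim1,\qquad\Big\|\sum_gF_g^2\Big\|\lesssim1,\qquad\sum_g\|DF_g\|^2\lesssim L^{-3}.
\end{equation}

Let $B_g=\G_L\cap\{F_g>0\}$. By Lemma \ref{tube}(1) and \eqref{tau}, on $B_g$ there are $k\in\Gamma$ and integers $i,j\in[-L,L]$ with
$$j-i\ge cL,\qquad\rho(\gamma_i,ko)+\rho(\gamma_j,kgo)\lesssim L^{1/4}.$$
Given $\gamma_i$, this confines $\gamma_j$ to a set of measure $e^{O(L^{1/4})}$. By Lemma \ref{good}(1) and a union bound, there is $c_2>0$ such that $\mu(B_g)\le e^{-c_2L}$ for all $g$.

In particular $\mu(F_g>0)\le\frac12$, so $\Var(F_g)\ge\frac12\mu(F_g^2)$ by Cauchy--Schwarz. Summing over $g$ and using \eqref{Fg}, we get $C_P(L)\gtrsim L^3$.

The function $U=c_2L1_{B_g}-\log2$ satisfies $\mu(e^U)\le1$. By the entropy inequality,
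$$\Ent(F_g^2)\ge\mu(UF_g^2)=c_2L\,\mu(F_g^2;\G_L)-\mu(F_g^2)\log2.$$
Summing over $g$ gives $\sum_g\Ent(F_g^2)\gtrsim L$, and so $C_{LS}(L)\gtrsim L^4$.

Finally let $F=\sum\varepsilon_gF_g$, with independent random signs, the sum being over a sufficiently large finite subset of $\Gamma$. We have
$$\Theta_L(t)\|F\|_4^2\ge\Var(P_tF)\ge\Var(F)-t\|DF\|^2.$$
The average of $\|F\|_4^4$ over the signs is at most $3\|\sum_gF_g^2\|^2\lesssim1$. Averaging the last display and using \eqref{Fg}, we obtain $\Theta_L(t)\ge c-Ct/L^3$. This proves the three lower bounds. The matching upper bounds for $\partial M=\emptyset$ are Theorem \ref{T32}(2).
\hfill$\square$

\end{document}
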